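\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assmpn}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\def\ep{\epsilon}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\cL{\mathcal L}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cT{\mathcal T}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\neg{\mathfrak o}
\def\tr{\operatorname{tr}}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{An Eyring--Kramers law for two time-scale systems\\ with chaotic fast motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We find the exact asymptotics of the switching time between stable states of a fully coupled two time-scale system whose fast variable is moved by expanding maps. Random jumps are allowed but not needed: the system may be deterministic, with a random initial condition. In any dimension, we prove that the switching time is asymptotically exponential and compute its mean up to a factor $1+o(1)$. The prefactor involves the eigenvectors of the fast transfer operator, and an example shows that the large deviation rate function does not determine it.
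\end{abstract}

\tableofcontents

\section{Introduction}

A slow variable coupled to a rapidly fluctuating one follows an averaged differential equation over bounded times. If this equation has several stable states, then over much longer times the fluctuations carry the slow variable from one to another. Estimating the rate of these switches is a main purpose of large deviation theory for multi-scale systems. It is the biological motivation given by Kumar and Popovic \cite{KP} for their work on two time-scale jump-diffusions. It is also a basic question in Hasselmann's picture of climate \cite{Has}, where the fast variable is the weather, and is deterministic and chaotic.

Large deviations for fully coupled systems with a noisy fast variable have been studied by Veretennikov \cite{Ver}, Puhalskii \cite{Puh}, Kumar and Popovic \cite{KP}, Budhiraja et al.\ \cite{BDG}, and Kraaij and Schlottke \cite{KS}. For hyperbolic and expanding fast dynamics, Kifer \cite{Kif} proved large deviation bounds and found the logarithmic asymptotics of switching times. De Simoi and Liverani \cite{DL16,DL18} obtained finer limit theorems and metastability estimates for expanding circle maps. These results leave a factor $e^{o(1/\ep)}$ in the switching time undetermined.

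For reversible diffusions this factor is given by the Eyring--Kramers formula, proved in \cite{BEGK,HKN} and extended to non-reversible processes with a Gibbs measure in \cite{LMS,LM,BLM}. Without a known invariant measure, it was derived formally by Maier and Stein \cite{MS} and by Bouchet and Reygner \cite{BR} for diffusions, and by Newby \cite{New} for multi-scale gene networks. Exit of such diffusions through a non-characteristic boundary is treated rigorously in \cite{LMN}. For a deterministic fast motion we know of no result of this precision, even with one slow variable and no feedback.

In this paper we prove an Eyring--Kramers law for fully coupled systems with expanding fast motion (Theorem~\ref{main}). Both variables may have any dimension. We assume no reversibility, and no uniqueness or nondegeneracy of the most likely switching path. As a simple instance, take
\begin{equation}\label{toy}
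X_{n+1}=X_n+\ep\,(X_n-X_n^3+\cos2\pi Y_n),\qquad Y_{n+1}=3Y_n \bmod 1,
\end{equation}
with $X_0=-1$ and $Y_0$ uniform. The number of steps needed to reach $1/2$ is asymptotically exponential with mean $\sqrt2\,\pi\,\ep^{-1}e^{\Delta/\ep}$, where $\Delta$ is given in Section~\ref{sec:toy}.

We start, as in \cite{KP}, from the principal eigenvalue problem for the fast motion and from test functions built with its eigenvector, and we carry the expansion one order further. There are two obstacles. The eigenvector is now a measure, typically singular, so it cannot be evaluated along an orbit. We truncate its Fourier series and show that the expansion survives integration along unstable manifolds. Also, the law of the system has no density, so elliptic estimates and capacities are unavailable. We obtain sharp asymptotics of the occupation measure by testing it against time-dependent Gaussian sub- and supersolutions.

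Several ingredients are borrowed. The decomposition along unstable manifolds is Dolgopyat's method of standard pairs \cite{Dol}. The time-dependent test functions are a real version of Gaussian beams \cite{Ral}. The error function ansatz at the saddle follows \cite{LM,BLM}, the use of a resolvent equation is in the spirit of \cite{LMaS}, and the regularity of the quasipotential is modelled on Day and Darden \cite{DD}. We work with smooth coefficients and bounded slow jumps, and we do not treat fast motions with contracting directions or flows.

\section{Two time-scale system}

Let $\omega_0,\omega_1,\dots$ be independent copies of a random element $\omega$, and consider on $\R^d\times\T^m$ the system
\begin{equation}\label{sys}
X_{n+1}=X_n+\ep\, b(X_n,Y_n,\omega_n),\qquad Y_{n+1}=f(X_n,Y_n,\omega_n),\qquad X_0=x_0,
\end{equation}
with $Y_0$ independent of the $\omega_n$. The case of most interest is the \emph{deterministic} one, in which $b$ and $f$ do not depend on $\omega$. Write $Pg(x,y)=\E\, g(x+\ep b,f)$ for the transition operator and $L_\ep=(P-I)/\ep$.

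\begin{assmpn}[Expansion condition]\label{a:exp}
The function $b$ and all partial derivatives of $b$ and $f$ in $(x,y)$ are bounded, uniformly in $\omega$. There is $\Lambda>1$ with $|\partial_yf\,e|\ge\Lambda|e|$ for all $e\in\R^m$ and all $(x,y,\omega)$.
\end{assmpn}

\noindent Only a bounded set of $x$ will matter, so unbounded coefficients as in \eqref{toy} can be cut off.

For $x,p\in\R^d$, define an operator on distributions $R$ on $\T^m$, and its adjoint on smooth functions, by
\[
\A_{x,p}R=\E\big[e^{p\cdot b}\,R\circ f(x,\cdot,\omega)\big],\qquad
\cL_{x,p}\varphi(y)=\E\sum_{f(x,y',\omega)=y}\frac{e^{p\cdot b(x,y',\omega)}\varphi(y')}{|\det\partial_yf(x,y',\omega)|}.
\]
Call a family of distributions \emph{smooth} if, for each $j$, it is locally a $C^j$ function of its parameters with values in the dual of some $C^k(\T^m)$. The following standard fact is proved in the Appendix.

\begin{lemma}\label{eig}
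There are a smooth function $H(x,p)$, a smooth function $h(x,p,y)>0$ and a smooth family of probability measures $r(x,p)$ on $\T^m$ with
\[
\A r=e^Hr,\qquad \cL h=e^Hh,\qquad \ip rh=1 .
\]
The function $H$ is convex in $p$, $H(x,0)=0$, and $r(x,0)=1$ is Lebesgue measure. If $R$ is a smooth family with $\ip Rh=0$, then $(e^H-\A)R_1=R$ is solved by a smooth family $R_1$.
\end{lemma}

Subscripts $x,p$ will denote derivatives from now on. The averaged equation is $\dot x=\bar b(x):=H_p(x,0)$. Let $x_*$ be an equilibrium at which all eigenvalues of $D\bar b$ have negative real part, and let $\B$ be its basin of attraction. The quasipotential, in its parametrization-free form, is
\[
V(x)=\inf_\gamma\int_0^1\sup\{p\cdot\dot\gamma:H(\gamma,p)\le0\}\,dt,
\]
where $\gamma$ runs over Lipschitz paths from $x_*$ to $x$. Put $\Delta=\inf_{\partial\B}V$.

\begin{assmpn}[Saddle condition]\label{a:sad}
The infimum $\Delta$ is finite and is attained at exactly one point $z$. This point is a hyperbolic equilibrium of $\bar b$ with one unstable direction, of eigenvalue $\lambda>0$. One branch of its unstable manifold lies in $\B$ and the other lies outside $\overline\B$.
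\end{assmpn}

\begin{assmpn}[Nondegeneracy condition]\label{a:nd}
For some $\Delta'>\Delta$ the set $\{V\le\Delta'\}$ is bounded. For $x$ in a neighbourhood of its closure, $H_{pp}(x,\cdot)$ is positive definite and $H(x,p)\to\infty$ as $|p|\to\infty$.
\end{assmpn}

\noindent From here on $V$ stands for $\min(V,\Delta')$. Let $K=\overline\B\cap\{V\le\Delta\}$.

\begin{assmpn}[Domain condition]\label{a:dom}
$D$ is a bounded open set containing $K$. Every averaged orbit that stays in $\overline D$ for all $t\ge0$ converges to $x_*$ or to $z$.
\end{assmpn}

\noindent We study $\tau_\ep=\min\{n:X_n\notin D\}$. Any small neighbourhood of $K$ can serve as $D$. For a bistable averaged equation one can take a large ball with a small closed ball around the second stable state removed.

\subsection{Examples}

\begin{ex}\label{ex:per}
In the deterministic case $H(x,p)$ is the topological pressure of $p\cdot b-\log|\det\partial_yf|$. Suppose that $0$ is interior to the convex hull of the averages of $b(x,\cdot)$ over finitely many periodic orbits of $f(x,\cdot)$. The variational principle gives $H(x,p)\ge c|p|-C$. No function $e\cdot b(x,\cdot)$ with $e\ne0$ is cohomologous to a constant, so $H_{pp}>0$ \cite[Chapter 4]{PP}. Thus both requirements on $H$ in Assumption~\ref{a:nd} hold at $x$.

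For instance, let $m=d$, $b_i=\beta_i(x)+\cos2\pi y_i$ and $f_i=3y_i+a_i(x,y)\sin2\pi y_i$, with $a_i$ small in $C^1$. The points of $\{0,\frac12\}^d$ are fixed, so the condition holds wherever $\max_i|\beta_i(x)|<1$.
\end{ex}

\begin{ex}
If the steps of \eqref{sys} are made at the jump times of a Poisson process of intensity $1/\ep$, we get a fully coupled pure jump process with generator $L_\ep$ and the scaling of \cite{KP}. Our theorem applies to its exit time in place of $\ep\tau_\ep$. When $f$ does not depend on $\omega$, the frozen fast process stays on the orbit of its starting point, so the positive transition density required in \cite{KP} does not exist.
\end{ex}

\section{Eyring--Kramers law}

We first describe where the prefactor comes from. For smooth $\psi(x)$ and $R(x,y)$, Taylor's formula gives, with $p=\nabla\psi(x)$,
\begin{equation}\label{formal}
\begin{gathered}
e^{-\psi/\ep}P(e^{\psi/\ep}R)=\A R+\ep\A^{(1)}R+O(\ep^2),\\
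\A^{(1)}R=\sum_i\A_{p_i}\partial_{x_i}R+\frac12\sum_{i,j}\partial_{ij}\psi\,\A_{p_ip_j}R .
\end{gathered}
\end{equation}
This suggests taking $R=a(x)\,r(x,\nabla\psi(x))$. That choice is only formal until Section~\ref{sec:pairs}, but the following algebra is exact. Define
\begin{equation}\label{H1}
J=\tfrac12H_p+\ip{r_p}h,\qquad H_1=e^{-H}\sum_i\ip{\A_{p_i}r_{x_i}}h-J\cdot H_x ,
\end{equation}
and note that $H_1(x,0)=0$. Differentiating $\A r=e^Hr$ in $p$ and pairing with $h$ gives
\begin{gather*}
\ip{\A_{p_i}r}h=e^HH_{p_i},\\
\ip{\A_{p_ip_j}r+\A_{p_i}r_{p_j}+\A_{p_j}r_{p_i}}h=e^H(H_{p_ip_j}+H_{p_i}J_j+H_{p_j}J_i).
\end{gather*}
Put $\cH(x)=H(x,\nabla\psi(x))$, so that $\nabla^2\psi\,H_p=\nabla\cH-H_x$. With $A:B=\tr(AB)$, we obtain
\begin{equation}\label{transport}
e^{-H}\ip{\A^{(1)}(ar)}h=\cT_\psi a:=H_p\cdot\nabla a+\big(\tfrac12H_{pp}:\nabla^2\psi+H_1+J\cdot\nabla\cH\big)a .
\end{equation}

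We use two solutions of $\cH=0$, one attached to $x_*$ and one to $z$. Their properties are proved in the Appendix.

\begin{lemma}\label{geo}
\begin{itemize}
\item[(a)] $V$ is Lipschitz, positive away from $x_*$, and $H(x,\nabla V)\le0$ a.e. Let $\Omega$ be the set of points of $\{V<\Delta\}\subset\B$ near which $V$ is smooth. Then $x_*\in\Omega$ and $H(x,\nabla V)=0$ on $\Omega$. Backward orbits of $v=H_p(x,\nabla V)$ stay in $\Omega$ and converge to $x_*$. At $x_*$, the eigenvalues of $Dv$ have positive real part, $\nabla^2V>0$, and $\Sigma_*=(\nabla^2V)^{-1}$ solves $Dv\,\Sigma_*+\Sigma_*Dv^T=H_{pp}$.
\item[(b)] Near $z$ there is a smooth function $\xi$, negative on $\B$, zero on $\partial\B$ and positive elsewhere, such that $W=\xi^2/2$ solves $H(x,-\nabla W)=0$ and $H_{pp}:\nabla^2W=2\lambda$ at $z$. The field $w=H_p(x,-\nabla W)$ has a linearly stable equilibrium at $z$, and $w\cdot\nabla\xi=(-\lambda+O(|x-z|))\xi$.
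\item[(c)] Let $N_t=\{|x-z|_*<t\delta_0\}$, $0<t\le5$, where the Euclidean norm $|\cdot|_*$ and the small number $\delta_0$ are such that $w$ points strictly inward on each $\partial N_t$. Then $\cE=V+W-\Delta\ge0$ on $N_5$. The set $\Gamma=\{x\in N_5\setminus\{z\}:\cE(x)=0\}$ is a nonempty union of orbits of $w$ in $N_5$, and $\Gamma\subset\Omega\cap\{\xi<0\}$.
\end{itemize}
\end{lemma}

On $\Gamma$ we have $\nabla\cE=0$, so $v=w$. The orbits of $v$ through $\Gamma$ run from $x_*$ to $z$ and are called \emph{instantons}. For $x\in\Omega$, and for $x\in N_5$ with $\xi(x)<0$, respectively, define
\begin{align}
\rho_*(x)&=\sqrt{\det\nabla^2V(x_*)}\;\exp\int_{-\infty}^0\big(H_1-\tr H_{xp}-\tfrac12H_{pp}:\nabla^2V\big)dt,\label{rho1}\\
\rho_z(x)&=\lim_{T\to\infty}\frac1{|\xi(x_T)|}\exp\int_0^T\big(H_1-\tfrac12H_{pp}:\nabla^2W\big)dt .\label{rho2}
\end{align}
The first integral is along the orbit of $v$ ending at $x$, with $p=\nabla V$. The second is along the orbit $x_t$ of $w$ starting at $x$, with $p=-\nabla W$. By Lemma~\ref{geo} the first integrand vanishes at $x_*$ and the second equals $-\lambda$ at $z$, so both functions are finite and positive. Let $\cS=\{x\in\partial N_2:\cE(x)<\eta_0\}$ with $\eta_0>0$ small, let $\mathbf n$ be the unit normal to $\cS$, and put
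\begin{equation}\label{rate}
k_\ep=\frac1{2\pi}\,(2\pi\ep)^{-(d-1)/2}\int_\cS\rho_*\,\rho_z\,|w\cdot\mathbf n|\,e^{-(V+W)/\ep}\,dS .
\end{equation}
Since $\cE$ vanishes to second order on $\Gamma$,
\begin{equation}\label{ksize}
c\,e^{-\Delta/\ep}\le k_\ep\le C\ep^{-(d-1)/2}e^{-\Delta/\ep}.
\end{equation}

Stopping the system at $\tau_\ep$ would cut unstable manifolds, so we kill it smoothly. A \emph{killing function} is a smooth $\kappa:\R^d\to[0,1]$ that vanishes near $K$, is positive off $\overline D$, and equals $1$ outside a compact set. For $\alpha\in(0,1]$ set
\[
\Pi_n=\prod_{j=0}^n\big(1+\kappa(X_j)+\ep\alpha k_\ep\big)^{-1}.
\]
Most of the paper is devoted to the next lemma.

\begin{lemma}\label{key}
Suppose Assumptions \ref{a:exp}--\ref{a:dom} hold, $V(x_0)<\Delta$, and $Y_0$ has a smooth positive density. For any killing function, uniformly in $\alpha\in(0,1]$ as $\ep\to0$,
\[
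(1+\alpha)\,k_\ep\,\ep\sum_{n\ge0}\E\,\Pi_n\to1,\qquad \sum_{n\ge0}\E\big[\Pi_ne^{V(X_n)/\ep}\big]\le e^{(\Delta+o(1))/\ep}.
\]
\end{lemma}

\begin{thm}\label{main}
Suppose Assumptions \ref{a:exp}--\ref{a:dom} hold, $V(x_0)<\Delta$, and $Y_0$ has a bounded density. Then, as $\ep\to0$,
\[
\E\,\tau_\ep=\frac{1+o(1)}{\ep k_\ep},\qquad \mathbb P(\ep k_\ep\tau_\ep>t)\to e^{-t}\quad(t\ge0).
\]
Moreover $\mathbb P(V(X_{\tau_\ep})>\Delta+\eta)\to0$ for every $\eta>0$.
\end{thm}

\begin{proof}
First let the density be smooth and positive, and write $\zeta=\ep\alpha k_\ep$. If $\kappa$ vanishes on $\overline D$, then
\begin{equation}\label{sandwich}
\zeta\sum_n\Pi_n\ge\zeta\sum_{n<\tau_\ep}(1+\zeta)^{-n-1}=1-(1+\zeta)^{-\tau_\ep}.
\end{equation}
If instead $\kappa=1$ outside a compact subset of $D$, then $X_n$ makes at least $c/\ep$ steps in $\{\kappa=1\}$ before leaving $D$. In this case $\zeta\sum_n\Pi_n\le1-(1+\zeta)^{-\tau_\ep}+(2/3)^{c/\ep}$. Lemma~\ref{key} for these two choices gives $\E(1+\zeta)^{-\tau_\ep}\to1/(1+\alpha)$ for $\alpha\in(0,1]$. This is convergence of $\ep k_\ep\tau_\ep$ in law to a standard exponential variable.

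Dividing \eqref{sandwich} by $\alpha$ and letting $\alpha\downarrow0$ gives $\limsup\ep k_\ep\E\tau_\ep\le1$, by the uniformity in Lemma~\ref{key}. Fatou's lemma gives the opposite bound. For the first choice of $\kappa$ we have $\Pi_{\tau_\ep}\ge\frac13(1+\zeta)^{-\tau_\ep}$, so the last claim follows from the second estimate of the lemma and the tightness of $\zeta\tau_\ep$.

The statements about probabilities extend to any density by approximation in $L^1$. For uniform $Y_0$ we have shown that $\ep k_\ep\tau_\ep$ is uniformly integrable as $\ep\to0$. This property, and with it the convergence of means, passes to bounded densities.
\end{proof}

On $\Gamma$ we have $\nabla^2\cE\,w=0$. Let $\det'\nabla^2\cE$ be the determinant of the restriction of $\nabla^2\cE$ to $w^\perp$.

\begin{cor}\label{cor}
(i) If $\det'\nabla^2\cE>0$ on $\Gamma\cap\cS$, then there are finitely many instantons and
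\[
k_\ep\sim\frac{e^{-\Delta/\ep}}{2\pi}\sum_{x\in\Gamma\cap\cS}\frac{\rho_*\rho_z|w|}{\sqrt{\det'\nabla^2\cE}}(x).
\]
(ii) Suppose there is one instanton $\gamma$, and $\nabla^2V(\gamma(t))$ tends to an invertible matrix $M$ as $t\to\infty$. This always holds when $d=1$. Then
\[
k_\ep\sim\frac\lambda{2\pi}\sqrt{\frac{\det\nabla^2V(x_*)}{|\det M|}}\;\exp\Big(\int_\gamma\big(H_1-\tr H_{xp}-\tfrac12H_{pp}:\nabla^2V\big)dt\Big)\,e^{-\Delta/\ep}.
\]
\end{cor}

\begin{proof}
The Hessian of $\cE|_\cS$ at a point of $\Gamma$ has determinant $(w\cdot\mathbf n)^2|w|^{-2}\det'\nabla^2\cE$, so (i) is Laplace's method. For (ii), the formula for the determinant of a rank one perturbation gives, on $\Gamma$,
\[
\det(\nabla^2V+\xi\nabla^2\xi)=\det(\nabla^2\cE-\nabla\xi\otimes\nabla\xi)=-(w\cdot\nabla\xi)^2|w|^{-2}{\det}'\nabla^2\cE .
\]
Hence (i) applies for small $\delta_0$. By Theorem~\ref{main} its constant does not depend on $\delta_0$. Let $\delta_0\to0$ and use $\rho_z|w\cdot\nabla\xi|\to\lambda$.
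\end{proof}

Apart from $H_1$, the expression in (ii) is the formula of \cite{BR} for diffusions, written in terms of $H$. The proof of Lemma~\ref{key} has four steps.
\begin{itemize}
\item We decompose the occupation measure along unstable manifolds and justify \eqref{formal} for distributions (Section~\ref{sec:pairs}).
\item We show that inside $\Omega$ the occupation measure behaves like a multiple of $\rho_*e^{-V/\ep}$ (Section~\ref{sec:well}).
\item We build an approximate probability of escape near $z$ and compute its flux (Section~\ref{sec:flux}).
\item We control the errors of the last two steps by an exponential moment bound (Section~\ref{sec:end}).
\end{itemize}
Throughout, $\ep$ is small and the constants $c,C>0$ do not depend on $\ep$ or $\alpha$.

\subsection{Unstable manifolds and test functions}\label{sec:pairs}

Fix $0\le\vartheta\in C_c^\infty((-1,1)^m)$ with $\sum_{j\in\mathbb Z^m}\vartheta(\cdot-j)=1$. A \emph{shape} is a pair $\ell=(u,\varphi)$ of smooth functions on $[-1,1]^m$, with values in $\R^d$ and $\R$, such that $\operatorname{supp}\varphi\subset\operatorname{supp}\vartheta$. A set of shapes is \emph{bounded} if it is bounded in every $C^k$ norm. For a function $g$ on $\R^d\times\T^m$ put
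\[
\br g(x,\ell)=\int g(x+\ep u(y),y)\,\varphi(y)\,dy .
\]

\begin{lemma}\label{pairs}
There is a bounded set $\mathfrak F$ of shapes, independent of $\ep$ and $\alpha$, with $\int\varphi=1$ and $\varphi\ge c\vartheta$, and there is a finite positive measure $\mu=\mu_{\ep,\alpha}$ on $\R^d\times\mathfrak F$, such that for bounded $g$
\begin{gather}
\int\br g\,d\mu=\ep\sum_n\E[\Pi_ng(X_n,Y_n)],\label{mu}\\
\int\br{(\alpha k_\ep+\kappa/\ep)g-L_\ep g}\,d\mu=\E\,g(x_0,Y_0).\label{res}
\end{gather}
\end{lemma}

\begin{proof}
Condition on the $\omega_n$ and lift $y$ to $\R^m$. We claim that $Y_0\mapsto Y_n$ is a diffeomorphism, that $X_n=\mathsf x_n(Y_n)$, and that $Y_n$ has a density $\varrho_n$ under the weight $\Pi_n$, with
\[
\|D^k\mathsf x_n\|_\infty\le C_k\ep,\qquad\|D^k\log\varrho_n\|_\infty\le C_k\qquad(k\ge1).
\]
Fix $\Lambda_1\in(1,\Lambda)$. Given the first bound for $k=1$, the map $T_n(y)=f(\mathsf x_n(y),y,\omega_n)$ expands by $\Lambda_1$, so it is a diffeomorphism of $\R^m$. Then
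\[
\mathsf x_{n+1}=\big(\mathsf x_n+\ep b(\mathsf x_n,\cdot,\omega_n)\big)\circ T_n^{-1},\qquad
\varrho_{n+1}=\frac{(\varrho_n/|\det DT_n|)\circ T_n^{-1}}{1+\kappa(\mathsf x_{n+1})+\ep\alpha k_\ep}.
\]
The chain rule gives $\|D^k\mathsf x_{n+1}\|\le(1+C\ep)\Lambda_1^{-k}\|D^k\mathsf x_n\|+C_k'\ep$, where $C$ is independent of $k$ and $C_k'$ involves only bounds of lower order. This proves the bounds on $\mathsf x_n$ by induction. After that, $\|D^k\log\varrho_{n+1}\|\le\Lambda_1^{-k}\|D^k\log\varrho_n\|+C_k''$ proves the others.

Both $\mathsf x_n$ and $\varrho_n$ are periodic under a sublattice of $\mathbb Z^m$, the image of $\mathbb Z^m$ under the linear part of $Y_0\mapsto Y_n$. Summing over its cosets $j$, the conditional expectation of $\Pi_ng(X_n,Y_n)$ is
\[
\sum_j\int g(\mathsf x_n(j+y),y)\,\varrho_n(j+y)\,\vartheta(y)\,dy .
\]
Each term is a positive multiple of $\br g(\mathsf x_n(j),\ell)$ for a shape of the required kind. This gives \eqref{mu}. For \eqref{res}, sum over $n$ the identity
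\[
\E\big[\Pi_{n+1}(1+\kappa(X_{n+1})+\ep\alpha k_\ep)g(X_{n+1},Y_{n+1})\big]=\E[\Pi_nPg(X_n,Y_n)].\qedhere
\]
\end{proof}

Write $g_\ep=O_w(\ep^j)$ if $\br{g_\ep}=O(\ep^j)$ uniformly for $x$ in compact sets and $\ell$ in any bounded set of shapes. Smooth factors can be absorbed in $\varphi$, and so can $e^{(\psi(x+\ep u)-\psi(x))/\ep}$. Therefore, if $g_\ep=O_w(1)$ and $\psi(x),a(x)$ are smooth,
\begin{equation}\label{rule}
\begin{gathered}
\br{e^{\psi/\ep}g_\ep}=O(e^{\psi(x)/\ep}),\\
\br{ae^{\psi/\ep}g_\ep}=a(x)\br{e^{\psi/\ep}g_\ep}+O(\ep|\nabla a(x)|+\ep^2)\,e^{\psi(x)/\ep}.
\end{gathered}
\end{equation}

For a smooth family $R(x)$, let $R^\flat(x,y)$ be its Fourier series in $y$, truncated at frequency $\ep^{-\sigma}$. The Fourier coefficients of each $\partial_x^jR$ grow at most polynomially. We take $\sigma>0$ so small that, for all families occurring in a given computation,
\begin{equation}\label{flat1}
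\text{the derivatives of $R^\flat$ in $(x,y)$ of order at most $5$ are $O(1/\ep)$ pointwise.}
\end{equation}
Smooth functions have rapidly decreasing Fourier coefficients. So, whatever $\sigma>0$ is,
\begin{equation}\label{flat2}
\ip{\partial_x^j(R^\flat-R)}\varphi=O(\ep^2)\quad\text{for }|j|\le5,
\end{equation}
uniformly for $\varphi$ in bounded subsets of $C^\infty$.

\begin{lemma}\label{calc}
Let $R$ be a smooth family and $\psi$ a smooth function. Then $R^\flat=O_w(1)$, and with $p=\nabla\psi(x)$,
\begin{align}
\br{e^{\psi/\ep}R^\flat}(x,\ell)&=e^{\psi(x)/\ep}\big(\ip{R(x)}{e^{p\cdot u}\varphi}+O(\ep)\big),\label{calc1}\\
P(e^{\psi/\ep}R^\flat)&=e^{\psi/\ep}\big((\A R+\ep\A^{(1)}R)^\flat+O_w(\ep^2)\big).\label{calc2}
\end{align}
\end{lemma}

\begin{proof}
If the third $x$-derivatives of $g_\ep$ are $O(1/\ep)$ pointwise, then
\begin{equation}\label{taylor}
\br{g_\ep}(x,\ell)=\sum_{|j|\le2}\frac{\ep^{|j|}}{j!}\ip{\partial_x^jg_\ep(x,\cdot)}{u^j\varphi}+O(\ep^2).
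\end{equation}
With \eqref{flat1} and \eqref{flat2}, this gives $R^\flat=O_w(1)$ and \eqref{calc1}.

Carry the expansion \eqref{formal} one order further and apply it to the function $R^\flat$. By \eqref{flat1},
\[
e^{-\psi/\ep}P(e^{\psi/\ep}R^\flat)=\sum_{i=0}^2\ep^i\A^{(i)}R^\flat+O(\ep^2)\quad\text{pointwise}.
\]
Here $\A^{(0)}=\A$, and $\A^{(i)}R$ is a sum of terms $\E[c_j\,(\partial_x^jR)\circ f]$ with $|j|\le i$ and smooth coefficients $c_j$. The adjoints of these weighted compositions, and their $x$-derivatives, preserve bounded subsets of $C^\infty$. By \eqref{flat2}, the $x$-derivatives of order at most $2$ of
\[
\A^{(i)}R^\flat-(\A^{(i)}R)^\flat=\A^{(i)}(R^\flat-R)+\big(\A^{(i)}R-(\A^{(i)}R)^\flat\big)
\]
are therefore $O(\ep^2)$ when tested on such subsets. Those of order $3$ are $O(1/\ep)$ pointwise. By \eqref{taylor} the difference is $O_w(\ep^2)$. Since $(\A^{(2)}R)^\flat=O_w(1)$, we get \eqref{calc2}.
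\end{proof}

Define $\hat r(x,p,\ell)=\ip{r(x,p)}{e^{p\cdot u}\varphi}$ for $\ell\in\mathfrak F$. Because $r$ is a probability measure and $\varphi\ge c\vartheta$, this function is bounded above and away from zero on compact sets of $(x,p)$. It is smooth in $(x,p)$ uniformly in $\ell$, and $\hat r(x,0,\ell)=1$.

Given $\psi$ and $a$, Lemma~\ref{eig} and \eqref{transport} let us solve $(e^H-\A)R_1=\A^{(1)}(ar)-e^H(\cT_\psi a)r$. Our test function is $g[\psi,a]=e^{\psi/\ep}(ar+\ep R_1)^\flat$. By Lemma~\ref{calc},
\begin{equation}\label{wkb}
\begin{aligned}
\br{g[\psi,a]}&=e^{\psi/\ep}\big(a\,\hat r(x,\nabla\psi,\ell)+O(\ep)\big),\\
Pg[\psi,a]&=e^{\cH}\big(g[\psi,a]+\ep(\cT_\psi a)e^{\psi/\ep}r^\flat\big)+e^{\psi/\ep}O_w(\ep^2).
\end{aligned}
\end{equation}
The distributions here are combinations of a fixed finite list of families, evaluated at $(x,\nabla\psi)$. So $\sigma$ and the error terms are uniform when $\psi$ and $a$ range over bounded subsets of $C^\infty$.

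\subsection{The occupation measure inside the well}\label{sec:well}

Let $|\mu|$ be the mass of $\mu$, and put
\[
\Xi=e^{\Delta/\ep}+\int e^{V(x)/\ep}d\mu<\infty .
\]
The symbol $\neg$ denotes any quantity with this property: for each $\theta>0$ there is $c>0$ such that
\[
|\neg|\le\theta|\mu|+e^{-c/\ep}\,\Xi\qquad\text{for all small $\ep$, uniformly in $\alpha$}.
\]
Let $\nu$ be the $x$-marginal of $e^{V(x)/\ep}\hat r(x,\nabla V(x),\ell)\,\mu(dx,d\ell)$ on $\Omega$. The next lemma says that, on the scale $\sqrt\ep$, $\nu$ behaves like $|\mu|(2\pi\ep)^{-d/2}\rho_*dx$.

\begin{lemma}\label{beam}
Let $B\subset\Omega$ be a closed ball and $g\in C(B)$. Let $\Psi$ range over a $C^3$-bounded set of functions on $B$ with $\nabla^2\Psi\ge cI$, whose minimum points $\hat x$ stay away from $\partial B$. Then, uniformly in $\Psi$,
\[
\int_Bg\,e^{-(\Psi-\Psi(\hat x))/\ep}d\nu=\frac{g(\hat x)\rho_*(\hat x)}{\sqrt{\det\nabla^2\Psi(\hat x)}}\,|\mu|+\neg .
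\]
\end{lemma}

\begin{proof}
The complement of any fixed neighbourhood of $\hat x$ contributes at most $e^{-c/\ep}\Xi$. So it is enough to treat $g=1$. All estimates below are uniform in $\Psi$, by compactness.

\emph{Step 1: the phase.} Let $\gamma(s)$, $s\le0$, be the orbit of $v$ with $\gamma(0)=\hat x$, and let $A(s)=H_{pp}(\gamma,\nabla V(\gamma))$. Solve
\begin{equation}\label{lyap}
\Sigma'=Dv\,\Sigma+\Sigma\,Dv^T-A,\qquad\Sigma(0)=\nabla^2\Psi(\hat x)^{-1}.
\end{equation}
By variation of constants $\Sigma(s)>0$ for $s\le0$. By Lemma~\ref{geo}(a), $(\gamma,\Sigma)\to(x_*,\Sigma_*)$ exponentially fast as $s\to-\infty$. Put $\zeta=x-\gamma(s)$ and
\[
Q=\tfrac12\zeta\cdot\Sigma^{-1}\zeta,\qquad
\psi(s,x)=V(\gamma)+\nabla V(\gamma)\cdot\zeta+\tfrac12\zeta\cdot\nabla^2V(\gamma)\zeta-Q .
\]
The coefficients of this polynomial vanish at $(x_*,\Sigma_*)$. Hence, for small $\beta>0$, $\psi$ and each of its derivatives are $O(e^{\beta s})$ for bounded $\zeta$.

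Write $\psi=V-Q-V_3$, where $V_3=O(|\zeta|^3)$ is the Taylor remainder of $V$. We have $(\partial_s+v\cdot\nabla)V_3=O(|\zeta|^3)$, and \eqref{lyap} gives
\[
(\partial_s+v\cdot\nabla)Q=\tfrac12\nabla Q\cdot A\nabla Q+O(|\zeta|^3).
\]
Expanding $H$ and $H_p$ around $\nabla V$, we obtain
\begin{align*}
\partial_s\psi+H(x,\nabla\psi)&=O(e^{\beta s}|\zeta|^3),\\
\partial_sQ+H_p(x,\nabla\psi)\cdot\nabla Q&=-\tfrac12\nabla Q\cdot A\nabla Q+O(|\zeta|^3).
\end{align*}
The factor $e^{\beta s}$ appears because $H(x,0)=0$, so that every derivative of the left side of the first line is $O(e^{\beta s})$.

Decrease $\beta$ so that $\beta Q\le\frac14\nabla Q\cdot A\nabla Q$. For small $\theta>0$ define
\[
\psi^\pm=\psi\pm\theta e^{\beta s}Q,\qquad\cH^\pm=\partial_s\psi^\pm+H(x,\nabla\psi^\pm).
\]
Then $\pm\cH^\pm\le e^{\beta s}(C|\zeta|^3-c\theta|\zeta|^2+C\theta^2|\zeta|^2)$. So there is $\delta\in(0,\theta)$ such that, for $|\zeta|\le\delta$,
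\begin{equation}\label{signs}
\pm\cH^\pm\le0,\qquad\psi^\pm\le V-c|\zeta|^2,\qquad\psi^-(0,\cdot)\le V-\Psi+\Psi(\hat x)\le\psi^+(0,\cdot).
\end{equation}
We also take $\delta$ so small that these tubes lie in a compact subset of $\Omega$. As $\cH^\pm$ vanishes to second order at $\zeta=0$, we have $|\nabla_{s,x}\cH^\pm|\le C\theta e^{\beta s}$ on them.

\emph{Step 2: the amplitude.} Let $\varkappa(s)=\frac12A:\nabla^2\psi+H_1(\gamma,\nabla V(\gamma))$, which is $O(e^{\beta s})$, and let $a(s)=\exp\int_s^0\varkappa$. From \eqref{lyap},
\[
(\log\det\Sigma)'=2\operatorname{div}v-A:\Sigma^{-1},\qquad \operatorname{div}v=\tr H_{xp}+A:\nabla^2V .
\]
Thus $\varkappa-\frac12(\log\det\Sigma)'$ is the integrand of \eqref{rho1}, and
\begin{equation}\label{ainf}
a(-\infty)=\rho_*(\hat x)\big(\det\nabla^2\Psi(\hat x)\big)^{-1/2}.
\end{equation}

Regard $s$ as an extra slow variable that increases by $\ep$ at each step. The extended system has Hamiltonian $p_s+H(x,p)$ and the same $r$, $h$ and $H_1$. For this system, \eqref{transport} gives $|\cT_{\psi^\pm}a|\le C\theta e^{\beta s}$ on $|\zeta|\le\delta$. Indeed, $a'=-\varkappa a$, and the bracket in \eqref{transport} differs from $\varkappa$ by $O(e^{\beta s}(\theta+|\zeta|))$, since $H_1(x,0)=0$.

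\emph{Step 3: comparison.} Let $g_s^\pm$ be $g[\psi^\pm,a]$ at time $s$, multiplied by a smooth cutoff in $\zeta$ that is supported in $|\zeta|<\delta$ and equals $1$ for $|\zeta|\le\delta/2$. For $|\zeta|\le\delta/4$, the quantity $\br{g_s^\pm}$ is positive and comparable to $e^{\psi^\pm/\ep}$, and \eqref{wkb} and \eqref{rule} give
\[
\br{Pg^\pm_{s+\ep}}=\big(e^{\cH^\pm}+O(\ep\theta e^{\beta s}+\ep^2)\big)\br{g^\pm_s}.
\]
For $|\zeta|>\delta/4$ both brackets are $O(e^{(V-c)/\ep})$ by \eqref{signs}, with $c$ depending on $\theta$.

Put $m^\pm(s)=\int\br{g_s^\pm}d\mu$ and apply \eqref{res} to $g^\pm_{s+\ep}$. On the tube $\kappa=0$. The term with $\alpha k_\ep$ and the right side of \eqref{res} are at most $e^{-c/\ep}\Xi$, the latter because $V(x_0)<\Delta$. Hence
\[
\pm\big(m^\pm(s+\ep)-m^\pm(s)\big)\le C\ep(\theta e^{\beta s}+\ep)\,m^\pm(s)+e^{-c/\ep}\Xi .
\]
Iterate this from $s=-T$ to $s=0$, where $T=\ep\lceil\ep^{-3/2}\rceil$. The coefficients of $m^\pm$ add up to $O(\theta+\sqrt\ep)$.

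At $s=-T$, both $\psi^\pm/\ep$ and $\nabla\psi^\pm$ tend to $0$ uniformly on the tube, and $\gamma(-T)\to x_*$. Also $\mu(|x-x_*|>\delta/8)\le e^{-c/\ep}\Xi$. So $m^\pm(-T)=a(-\infty)|\mu|+\neg$, and therefore
\[
\pm\big(m^\pm(0)-a(-\infty)|\mu|\big)\le C\theta|\mu|+e^{-c/\ep}\Xi .
\]
At $s=0$ we have $\hat r(x,\nabla\psi^\pm,\ell)=(1+O(\theta))\hat r(x,\nabla V,\ell)$ on the tube. By \eqref{signs}, the integral in the lemma lies between $(1-C\theta)m^-(0)$ and $(1+C\theta)m^+(0)$, up to $e^{-c/\ep}\Xi$. The constant multiplying $\theta$ does not depend on $\theta$, so \eqref{ainf} finishes the proof.
\end{proof}

\subsection{The flux through the saddle}\label{sec:flux}

Put $Z_\ep(x)=(\ep/2\pi)^{1/2}e^{-W(x)/\ep}$, and fix $\chi\in C_c^\infty(N_3)$ with $\chi=1$ on $N_2$. Let $\cV=\{x\in\overline N_4\setminus N_1:\cE(x)<\eta_0\}$. For small $\eta_0$ its closure lies in $\Omega\cap\{\xi<0\}$.

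\begin{lemma}\label{flux}
Let $g$ be continuous with compact support in the interior of $\cV$. Then
\[
\int g\,Z_\ep\,\hat r(x,\nabla V,\ell)\,d\mu=k_\ep\big(O(|\mu|)+\neg\big).
\]
If $g=\rho_z\,w\cdot\nabla\chi$ on $\Gamma\cap\cV$, then the integral is $k_\ep(|\mu|+\neg)$.
\end{lemma}

\begin{proof}
The field $\tilde v=\int_0^1H_p(x,-\nabla W+t\nabla\cE)\,dt$ equals $w$ on $\Gamma$ and satisfies
\[
\tilde v\cdot\nabla\cE=H(x,\nabla V)-H(x,-\nabla W)=0 .
\]
So, for small $\eta_0$, it crosses each $\partial N_t$ inward within $\cV$, and $\cV$ is the union of its orbit segments through $\cS$. Write $dx=j\,dt\,dS$ in these coordinates. Then $j=|\tilde v\cdot\mathbf n|$ on $\cS$, $\partial_t\log j=\operatorname{div}\tilde v$, and
\begin{equation}\label{box}
\int_\cV g\rho_*e^{-\cE/\ep}dx=\int_\cS\Big(\int g\rho_*j\,dt\Big)e^{-\cE/\ep}dS .
\end{equation}
Likewise $\int_\cV e^{-\cE/\ep}dx\le C\int_\cS e^{-\cE/\ep}dS$.

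On $\Gamma$ we have $\operatorname{div}\tilde v=\tr H_{xp}+\frac12H_{pp}:(\nabla^2V-\nabla^2W)$. By \eqref{rho1} and \eqref{rho2}, the product $\rho_*\rho_zj$ is constant along each instanton. For the special $g$, the inner integral in \eqref{box} therefore equals $\rho_*\rho_z|w\cdot\mathbf n|$ on $\Gamma\cap\cS$. The normalized measure $e^{-\cE/\ep}dS$ concentrates on this set.

The integral in the lemma equals $(\ep/2\pi)^{1/2}e^{-\Delta/\ep}\int ge^{-\cE/\ep}d\nu$. In view of \eqref{rate} and \eqref{box}, it remains to prove that
\begin{equation}\label{nu0}
\int ge^{-\cE/\ep}d(\nu-\nu_0)=\neg\,\ep^{-d/2}\int_\cV e^{-\cE/\ep}dx,\qquad\nu_0=|\mu|(2\pi\ep)^{-d/2}\rho_*dx .
\end{equation}
By a partition of unity, assume that $g$ is supported in a ball $B(x_1,\delta)$ with $B=\overline B(x_1,4\delta)\subset\cV$. For a large constant $M$, the functions $\Psi_{x'}=\cE+\frac M2|\cdot-x'|^2$, $x'\in B(x_1,2\delta)$, satisfy the hypotheses of Lemma~\ref{beam}. That lemma and Laplace's method give, uniformly in $x'$,
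\[
\int ge^{-\Psi_{x'}/\ep}d(\nu-\nu_0)=\neg\,\ep^{-d/2}\int_Be^{-\Psi_{x'}/\ep}dx .
\]
Multiply by $(M/2\pi\ep)^{d/2}$ and integrate over $x'$. The Gaussian factor integrates to at most $1$, and to $1+O(e^{-c/\ep})$ on the support of $g$. Since $\int_\cV e^{-\cE/\ep}dx\ge c\ep^{d/2}$, the resulting error is of the allowed size. This proves \eqref{nu0}.
\end{proof}

\begin{lemma}\label{balance}
Let $I=\int_{\{x\in N_1\}}e^{-W/\ep}d\mu$. Then
\[
c\,\ep^{3/2}I+k_\ep\neg\;\le\;1-(1+\alpha)k_\ep|\mu|\;\le\;k_\ep\neg .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a function near $z$.} Use the phase $\psi=-W$, for which $\cH=0$, and write $\cT=\cT_{-W}$. For small $\delta_0$ we have $\cT1\le-\lambda/2$ on $N_5$. Let $\Phi$ be the standard normal distribution function. Then $(P-I)\Phi(\xi/\sqrt\ep)=Z_\ep G_\ep$, where
\[
G_\ep(x,y)=\E\int_0^{(\xi(x+\ep b)-\xi(x))/\ep}e^{-\xi(x)t-\ep t^2/2}dt=G_0+\ep G_1+O(\ep^2)
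\]
is smooth in $(\ep,x,y)$, and $G_0=(1-\A1)/\xi$. The family
\[
R_0=\frac{1-r}\xi=\int_0^1\nabla\xi\cdot r_p(x,-t\xi\nabla\xi)\,dt
\]
is smooth across $\{\xi=0\}$ and satisfies $(\A-1)R_0=-G_0$.

Let $s_0=\ip{G_1+\A^{(1)}R_0}h$, and define along the orbits $x_t$ of $w$
\[
a_0(x)=\int_0^\infty s_0(x_t)\exp\Big(\int_0^t(\cT1)(x_{t'})\,dt'\Big)dt .
\]
This function is smooth, because all derivatives of the contracting flow are bounded, and it solves $\cT a_0=-s_0$. By \eqref{transport} we can therefore solve $(1-\A)R_1=G_1+\A^{(1)}(R_0+a_0r)$. Set
\[
q=\Phi(\xi/\sqrt\ep)+Z_\ep(R_0+a_0r+\ep R_1)^\flat .
\]
Lemma~\ref{calc} gives $L_\ep q=Z_\ep O_w(\ep)$. By \eqref{wkb}, the function $q_1=(\ep/2\pi)^{1/2}g[-W,1]$ satisfies $\br{L_\ep q_1}\le-cZ_\ep$. So, for a large constant $M$, the functions $q^\pm=q\pm M\ep q_1$ satisfy
\begin{equation}\label{qsign}
L_\ep q^\pm=Z_\ep O_w(\ep),\qquad\mp\br{L_\ep q^\pm}\ge\ep Z_\ep\quad\text{on }\overline N_4\times\mathfrak F .
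\end{equation}

\emph{Step 2: its form inside the basin.} Where $\xi<0$,
\[
\Phi(\xi/\sqrt\ep)=Z_\ep\int_0^\infty e^{\xi t-\ep t^2/2}dt=Z_\ep\big(m_0+\ep m_1+O(\ep^2)\big),\qquad m_0=-1/\xi,
\]
with a smooth remainder. Comparing with \eqref{formal} gives $G_1=(\A-1)m_1+\A^{(1)}m_0$. The leading amplitude of $q^\pm/Z_\ep$ is $m_0+R_0+a_0r=(a_0-1/\xi)r$, and
\[
\cT(a_0-1/\xi)=\ip{G_1+\A^{(1)}(R_0+a_0r)}h=0 .
\]
Moreover $|\xi|(a_0-1/\xi)\to1$ as $x\to z$. Integrating along $w$ shows that $a_0-1/\xi=\rho_z$. Since $\A^{(1)}(\chi R)-\chi\A^{(1)}R=\nabla\chi\cdot\A_pR$, we obtain on compact subsets of $\{\xi<0\}$
\[
L_\ep(\chi q^\pm)=Z_\ep\big((\rho_z\nabla\chi\cdot\A_pr)^\flat+O_w(\ep)\big).
\]

\emph{Step 3: a global function.} Let $K'=\{V\le\Delta\}\setminus\B$. This set is compact and $K\cap K'=\{z\}$. Let $\Gamma'=\Gamma\cap\overline N_3\setminus N_{3/2}$. Choose smooth compactly supported functions $\chi_1,\chi_2$ with values in $[0,1]$ as follows. The function $\chi_1$ is supported in the interior of $\cV$ and equals $1$ near $\Gamma'$. The function $\chi_2$ equals $0$ near $K\setminus N_1$ and $1$ near $K'\setminus N_1$. Solve $(1-\A)R_2=\chi_1\rho_z\nabla\chi\cdot(\A_p-w)r$, and put
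\[
F^\pm=\chi q^\pm+(1-\chi)\chi_2+\ep Z_\ep R_2^\flat .
\]
Near $\Gamma'$, Step 2 gives
\begin{equation}\label{source}
\br{L_\ep F^\pm}=Z_\ep\big(\rho_z(w\cdot\nabla\chi)\,\hat r(x,-\nabla W,\ell)+O(\ep)\big).
\end{equation}
Elsewhere we have three bounds.
\begin{itemize}
\item Everywhere, $F^\pm$ and $PF^\pm$ are $O_w(1)$.
\item Near a point of $K\setminus\{z\}$, they vanish if the point is outside $\overline N_3$. Otherwise $\xi<0$ there and they are $e^{-W/\ep}O_w(1)$.
\item Near a point of $K'\setminus\{z\}$, the same holds for $F^\pm-1$ and $PF^\pm-1$, now with $\xi>0$.
\end{itemize}
We have $V>\Delta$ off $K\cup K'$, and $V+W>\Delta$ on $N_5$ off $\Gamma\cup\{z\}$. By compactness, $|\br{L_\ep F^\pm}|\le e^{(V-\Delta-c)/\ep}$ outside the union of $N_{3/2}$ and any fixed neighbourhood of $\Gamma'$. The same bound holds everywhere for $\ep^{-1}\br{\kappa(F^\pm-1)}$. By \eqref{ksize}, such terms have integral at most $k_\ep e^{-c/\ep}\Xi$.

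\emph{Step 4: the balance.} In a small enough neighbourhood of $\Gamma'$, we may replace $-\nabla W$ by $\nabla V$ in \eqref{source} and drop the $O(\ep)$, with an error of at most $\theta\chi_1Z_\ep\hat r(x,\nabla V,\ell)$. Here $\theta>0$ is arbitrary. So Lemma~\ref{flux} gives
\begin{equation}\label{outer}
\int_{\{x\notin N_{3/2}\}}\br{L_\ep F^\pm}\,d\mu=k_\ep(|\mu|+\neg).
\end{equation}
Next apply \eqref{res} to $F^\pm$. This function vanishes near $x_*$, so $\int\br{F^\pm}d\mu=\neg$. Since $x_0\in K\setminus\{z\}$, we have $\E F^\pm(x_0,Y_0)=O(e^{-c/\ep})=k_\ep\neg$. Using also \eqref{res} with $g=1$,
\[
\int\br{L_\ep F^\pm}\,d\mu=\frac1\ep\int\br\kappa\,d\mu+k_\ep\neg=1-\alpha k_\ep|\mu|+k_\ep\neg .
\]
Subtract \eqref{outer}, and use \eqref{qsign} on $N_{3/2}$, near which $F^\pm=q^\pm$.
\end{proof}

\subsection{Exponential moment bound}\label{sec:end}

\begin{lemma}\label{crude}
For every $\eta>0$ and all small $\ep$, $\;\Xi\le e^{\eta/\ep}\big(|\mu|+e^{\Delta/\ep}(1+I)\big)$.
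\end{lemma}

\begin{proof}
Let $\mathcal U$ be the union of an open ball around $x_*$ on which $V<\eta$, and an open ball around $z$, inside $N_1$, on which $V<\Delta+\eta$ and $W<\eta$. By Assumption~\ref{a:dom} and compactness, every averaged orbit $x_t$ that starts in $\mathcal C=\overline D\setminus\mathcal U$ leaves $\mathcal C$ before a fixed time $T$. Take a smooth $g_0\ge0$ with zero set $\mathcal C$, and put $U_0(x)=-\int_0^T(1-t/T)g_0(x_t)\,dt$. On $\mathcal C$,
\[
\bar b\cdot\nabla U_0=-\frac1T\int_0^Tg_0(x_t)\,dt<0 .
\]
After multiplying $U_0$ by a cutoff and a small constant, it has compact support and $H(x,\nabla U_0)<0$ on $\mathcal C$. Since $\kappa>0$ off $\overline D$, for each small $t>0$ there is $c>0$ with $tH(x,\nabla U_0)\le\log(1+\kappa)-2c$ off $\mathcal U$.

Let $U$ be a mollification of $(1-t)V+tU_0$. By convexity of $H$, Lemma~\ref{geo}(a) and Jensen's inequality, we can arrange that
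\[
|U-V|\le\eta,\qquad H(x,\nabla U)\le\log(1+\kappa)-c\quad\text{off }\mathcal U,
\]
with $U$ constant outside a compact set. Apply \eqref{res} to $g=e^{U/\ep}r(x,\nabla U)^\flat$. By Lemma~\ref{calc} and \eqref{rule}, $\br g$ is comparable to $e^{U/\ep}$ and
\[
\int\big(1+\kappa-e^{H(x,\nabla U)}+O(\ep)\big)\br g\,d\mu\le Ce^{U(x_0)/\ep}.
\]
Hence $\int e^{U/\ep}d\mu\le Ce^{U(x_0)/\ep}+C\int_{\{x\in\mathcal U\}}e^{U/\ep}d\mu$. This is the claim with $5\eta$ in place of $\eta$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{key}]
Use the first inequality of Lemma~\ref{balance}, with $\theta=\frac12$ in the definition of $\neg$. For a fixed $c_1>0$ it gives
\[
c\,\ep^{3/2}I+\tfrac12k_\ep|\mu|\le1+k_\ep e^{-c_1/\ep}\Xi .
\]
By Lemma~\ref{crude} and \eqref{ksize}, it follows that $\Xi\le\ep^{-C}e^{\eta/\ep}(e^{\Delta/\ep}+e^{-c_1/\ep}\Xi)$ for every $\eta>0$. Since $\Xi$ is finite, taking $\eta<c_1$ arbitrarily small gives $\Xi\le e^{(\Delta+o(1))/\ep}$. As $V$ is Lipschitz, this is the second claim.

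Now $k_\ep|\mu|$ is bounded, and $k_\ep e^{-c/\ep}\Xi\to0$ for every $c>0$. Thus $k_\ep\neg\to0$, and Lemma~\ref{balance} gives $(1+\alpha)k_\ep|\mu|\to1$. By \eqref{mu} this is the first claim. All bounds were uniform in $\alpha$.
\end{proof}

\section{Examples}

\subsection{A double well driven by the tripling map}\label{sec:toy}

For \eqref{toy} we have $H(x,p)=(x-x^3)p+\mathcal P(p)$, where
\[
\mathcal P(p)=\lim_{n\to\infty}\frac1n\log\int_0^1\exp\Big(p\sum_{j<n}\cos(2\pi3^jy)\Big)dy
\]
is even. So $\bar b=x-x^3$, $x_*=-1$, $z=0$ and $\lambda=1$. By Example~\ref{ex:per}, $H$ is nondegenerate on the interval $\{|x-x^3|<1\}$. There the set $\{H(x,\cdot)\le0\}$ has endpoints $0$ and $p(x)$, where $\mathcal P(p(x))/p(x)=x^3-x$. Hence
\[
\Delta=\int_{-1}^0p(x)\,dx .
\]
Since $|\mathcal P'|<1$, we have $\mathcal P(p)\le|p|-c$ for $|p|\ge1$. So $|p(x)|\ge c/(1-|x-x^3|)$ near the ends of the interval, and the untruncated quasipotential tends to infinity there. All assumptions therefore hold with $D=(-2,\frac12)$. For small $\ep$ the exit is on the right, because $b>0$ for $x<-1.4$.

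We evaluate Corollary~\ref{cor}(ii). Neither $r$ nor $h$ depends on $x$. On the instanton, $\dot x=\upsilon(p):=\mathcal P'(p)-\mathcal P(p)/p$ and $\dot p=-H_x=-pH_{xp}$. Thus
\[
\big(H_1-H_{xp}-\tfrac12H_{pp}V''\big)dt=\Big(\frac{\upsilon(p)}2+\ip{r_p}h+\frac1p-\frac{\mathcal P''(p)}{2\upsilon(p)}\Big)dp .
\]
The bracket depends on $p$ alone and is continuous at $p=0$. Since $p$ starts and ends at $0$, the integral vanishes. Finally $V''(-1)=4/\mathcal P''(0)$ and $M=-2/\mathcal P''(0)$, so
\[
\E\,\tau_\ep\sim\frac{\sqrt2\,\pi}\ep\,e^{\Delta/\ep}.
\]
The prefactor is Kramers' classical one, although the barrier $\Delta$ depends on the nonquadratic function $\mathcal P$.

\subsection{Equal rate functions, different switching rates}

Keep $f(y)=3y$, and replace the drift $b$ of \eqref{toy} by
\[
b_A=b+g\circ f-g,\qquad g(x,y)=Ax\sin2\pi y,\quad A\in\R .
\]
The new operator is $e^{-pg}\A e^{pg}$. So $H$, and with it the large deviation rate function, does not depend on $A$. The eigenvectors are proportional to $e^{-pg}r$ and $e^{pg}h$.

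Their normalization does not affect $\int H_1dt$. Indeed, multiplying $r$ by $e^{\phi(x,p)}$ and $h$ by $e^{-\phi(x,p)}$ adds $H_p\phi_x-\phi_pH_x=d\phi/dt$ to $H_1$, and here $\phi(x,0)=0$. Let $\pi_p=hr$, which is an $f$-invariant probability measure of full support. By \eqref{H1}, the function $H_1$ changes by
\[
-p\int b_A\,g_x\circ f\,d\pi_p+H_x\int g\,d\pi_p=-\frac{A^2xp}2\int(\sin6\pi y-\sin2\pi y)^2d\pi_p .
\]
For the equality we used invariance, and the fact that $b$ and $\pi_p$ are even in $y$ while $g$ is odd. On the instanton $x<0<p$. Therefore, for a constant $c_0>0$ independent of $A$,
\[
\E\,\tau_\ep\sim\frac{\sqrt2\,\pi}\ep\,e^{-c_0A^2}\,e^{\Delta/\ep}.
\]
Systems with the same effective Hamiltonian can thus have switching times that differ by an arbitrarily large factor.

\appendix
\section{Appendix}

\begin{proof}[\bf Proof of Lemma \ref{eig}]
This is the Ruelle--Perron--Frobenius theorem \cite{Rue,Bal} combined with the perturbation argument of \cite[Section 8]{GL}. We recall the steps to show that averaging over $\omega$ does no harm.

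The inverse branches of $f$ contract by $1/\Lambda$. So $\cL$ maps the convex cone $\{\varphi>0:\operatorname{Lip}(\log\varphi)\le a\}$ into the cone with constant $a/\Lambda+C$. For large $a$ the second cone has finite Hilbert diameter in the first. Birkhoff's contraction theorem gives $H$, $h$, $r$, and exponentially fast uniform convergence $e^{-nH}\cL^n\varphi\to\ip r\varphi h$ for Lipschitz $\varphi$, locally uniformly in $(x,p)$. In particular $H=\lim n^{-1}\log\int\cL^n1$ is continuous, and convex in $p$. For $p=0$ we have $\A1=1$.

Differentiating along inverse branches gives
\[
\|e^{-nH}\cL^n\varphi\|_{C^k}\le C_k\big(\Lambda^{-n}\|\varphi\|_{C^k}+\|\varphi\|_{C^{k-1}}\big),
\]
so the convergence is exponential on every $C^k$, $k\ge1$. The resolvent of $\cL$ is therefore bounded on $C^k$ along a small circle around $e^H$, uniformly for nearby parameters. The operator $\cL:C^{k+j+1}\to C^k$ is of class $C^j$ in $(x,p)$. By the resolvent identity, the resolvent is of class $C^j$ as an operator $C^{k'}\to C^k$, for $k'$ large enough. Contour integrals give the same property for the spectral projection and the reduced resolvent, and hence the smoothness of $H$ and $h$. Taking adjoints gives the claims about $r$ and $R_1$.
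\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{geo}]
Take a smooth, convex, increasing, superlinear function $\Theta$ with $\Theta(t)=t$ for $t\le1$. Take a cutoff $\chi_0$ equal to $1$ near the closure of the sublevel set in Assumption~\ref{a:nd} and supported where $H$ is nondegenerate. Replace $H$ by $\chi_0\Theta(H)+(1-\chi_0)|p|^2/2$, regarded as a Hamiltonian on a large torus. This does not change $\min(V,\Delta')$, since paths from $x_*$ of length less than $\Delta'$ stay where the sets $\{H(x,\cdot)\le0\}$ are unchanged.

The new Hamiltonian is Tonelli. Its Lagrangian $\mathsf L$ is nonnegative and vanishes at $(x_*,0)$ and $(z,0)$. So its critical value is $0$, and $x_*$ and $z$ belong to the Aubry set. Let $\mathsf d(x,x')$ be the infimum of the action over all paths from $x$ to $x'$, of any duration. We use the following facts from weak KAM theory \cite{Fat,FS,CS}.
\begin{itemize}
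\item The quasipotential is $\mathsf d(x_*,\cdot)$. It is Lipschitz and semiconcave, and solves $H(x,\nabla V)=0$ where it is differentiable. The minimal action in a fixed time is uniformly semiconcave in each endpoint.
\item Call a curve \emph{calibrated} if the increments of $V$ along it equal its action. Every point is the end of a calibrated curve on $(-\infty,0]$. Calibrated curves lift to Hamiltonian orbits $(\gamma,p)$ in $\{H=0\}$. The function $V$ is differentiable at their interior points, and $p=\nabla V(\gamma)$ wherever $V$ is differentiable.
\item Every point is the start of a curve on $[0,\infty)$ along which $\mathsf d(\cdot,z)$ decreases by exactly the action.
\end{itemize}
On a calibrated curve, $dV/dt=p\cdot H_p\ge c|p|^2$. So $p\to0$ at an infinite end. The limit set there is compact and invariant under the averaged flow, and $V$ is constant on it.

(a) A small multiple of a quadratic Lyapunov function for $\bar b$ satisfies $H\le0$ near $x_*$. Hence $V>0$ away from $x_*$. A path leaving $\B$ crosses $\partial\B$, so $\{V<\Delta\}\subset\B$. The only compact invariant subset of $\B$ is $\{x_*\}$. Thus calibrated curves ending in $\{V<\Delta\}$ come from $x_*$.

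At an equilibrium, the linearized Hamiltonian system is
\[
\dot x=Bx+Ap,\qquad\dot p=-B^Tp,\qquad B=D\bar b,\quad A=H_{pp}.
\]
At $x_*$ its unstable space is $\{x=\Sigma_*p\}$, where $\Sigma_*>0$ solves $B\Sigma_*+\Sigma_*B^T+A=0$. A calibrated curve ending near $x_*$ stays in a small sublevel set of $V$, and $\{H(x,\cdot)\le0\}$ shrinks to $\{0\}$ as $x\to x_*$. So its lift lies on the local unstable manifold, which is a smooth graph over $x$. Therefore $V$ is smooth near $x_*$, with Hessian $\Sigma_*^{-1}$ at $x_*$. There $Dv=B+A\Sigma_*^{-1}=-\Sigma_*B^T\Sigma_*^{-1}$, which gives the claims at $x_*$.

It remains to show that if $\gamma$ is calibrated on $(-\infty,t_1]$ and lies in $\{V<\Delta\}$, then $\gamma(t)\in\Omega$ for $t<t_1$. Suppose $t_0<t_1$ is the first time with $\gamma(t_0)\notin\Omega$. For $t<t_0$, the Hessian $\nabla^2V(\gamma(t))$ is bounded above by semiconcavity. It is also bounded below. Indeed, $V(x)$ is at least $V(\gamma(t+t_1-t_0))$ minus the minimal action from $x$ to that point in time $t_1-t_0$, with equality at $x=\gamma(t)$.

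Now transport a small piece of the graph of $\nabla V$ along $\gamma$ by the Hamiltonian flow, up to time $t_0$. Its tangent planes before $t_0$ are the graphs of these bounded Hessians. So at time $t_0$ it is still, locally, the graph of a smooth map. If $V$ is differentiable at a point $x$ near $\gamma(t_0)$, then $\nabla V(x)$ is near $p(t_0)$, by semiconcavity. The backward orbit of $(x,\nabla V(x))$ is calibrated, so this point lies on the transported graph. Thus $\nabla V$ agrees a.e.\ with a smooth map near $\gamma(t_0)$, a contradiction.

(b) At $z$, choose $e$ with $B^Te=\lambda e$ and $e\cdot Ae=2\lambda$. The subspace $\{p=-(e\cdot x)e\}$ is invariant under the linearized system. On it $e\cdot\dot x=-\lambda\,e\cdot x$, and the other eigenvalues are the stable ones of $B$. So it is the stable space. The local stable manifold is therefore a Lagrangian graph $p=-\nabla W$ inside $\{H=0\}$, with $W(z)=0$ and $\nabla^2W(z)=e\otimes e$.

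This manifold contains $S\times\{0\}$, where $S$ is the local stable hypersurface of $\bar b$ at $z$. Hence $W$ and $\nabla W$ vanish on $S$, and $W=\xi^2/2$ for a smooth defining function $\xi$ of $S$. Since $w=\bar b$ is tangent to $S$, the function $w\cdot\nabla\xi$ is divisible by $\xi$, and the quotient is $-\lambda$ at $z$. Averaged orbits that start near $z$ on either side of $S$ follow the corresponding unstable branch. Both $\B$ and the complement of $\overline\B$ are open and invariant, so Assumption~\ref{a:sad} gives the statement about signs, after changing the sign of $\xi$ if necessary.

(c) The orbit of $w$ from $x$ to $z$ has action $W(x)$, so $\Delta\le V(x)+W(x)$. Suppose equality holds at $x\ne z$. Then $\xi(x)\ne0$, because $V>\Delta$ on $\partial\B\setminus\{z\}$. So $V(x)<\Delta$ and $\xi(x)<0$. The forward orbit of $w$ from $x$ is calibrated. Joining it to a calibrated curve that ends at $x$ gives a calibrated curve with $x$ in its interior, so $x\in\Omega$. This curve is the Hamiltonian orbit through $(x,-\nabla W(x))$. It therefore follows $w$ in both time directions while it remains in $N_5$, and $\cE$ is constant along it.

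Finally we show that $\Gamma$ is not empty. Every path from $x_*$ to $z$ crosses a small sphere around $x_*$. So there is $x$ with $0<V(x)<\Delta$ and $V(x)+\mathsf d(x,z)=\Delta$. Since $V+\mathsf d(\cdot,z)\ge\Delta$ everywhere, the curve from $x$ given by the third fact above is calibrated and has $V\le\Delta$. Extend it backward to $x_*$. Its momentum never vanishes, because $\{p=0\}$ is invariant and $V(x)>0$. So $V$ increases strictly along it, and it stays in $\B$. Its forward limit set lies in $K$ and does not contain $x_*$, so it misses $\B$ and equals $\{z\}$. The lift thus enters the local stable manifold of $(z,0)$. From then on $\cE$ is constant along the curve and tends to $0$, so the curve lies in $\Gamma$.
\end{proof}

\end{document}
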